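\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\Ta}{\mathcal{T}}
\newcommand{\Ya}{\mathcal{Y}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Ka}{\mathcal{K}}
\newcommand{\wdist}{\widetilde{d}}

\begin{document}

\title{On the Stability of Nonlinear Filters with Degenerate Signal Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Kalman-Bucy filter forgets its initial condition exponentially fast when the model is detectable and stabilisable. We prove a counterpart of this theorem for nonlinear models on arbitrary Polish state spaces. It requires no transition density, minorisation or convexity, it puts no restriction on the signal-to-noise ratio, and it allows mutually singular priors. As a consequence, the weak Harris theorem passes from a signal to its optimal filter. In particular, the optimal filter for the two-dimensional stochastic Navier-Stokes equations is exponentially stable at every viscosity and for every continuously differentiable Lipschitz sensor, even when only four Fourier modes are forced. The theorem also covers geometrically ergodic signals, and unstable time-varying signals with singular noise covariance.\medskip

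\emph{Keywords}: filter stability, asymptotic coupling, detectability, hypoellipticity, stochastic Navier-Stokes equations, Wasserstein distance.
\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

This article extends the exponential stability theorem for the Kalman-Bucy filter to the kind of model met in data assimilation, where the signal is nonlinear and infinite-dimensional and noise enters it in only a few directions.

The guiding example is the vorticity equation on the torus $[-\pi,\pi]^2$, observed in white noise:
\begin{equation}\label{NS}
\left\{
\begin{array}{rcl}
dw_t&=&\left(\kappa\,\Delta w_t-\mathsf{u}(w_t)\cdot\nabla w_t\right)dt+\sum_{k\in\Ka}q_k\,e_k\,dW^k_t\\[3pt]
dY_t&=&h(w_t)\,dt+dB_t.
\end{array}\right.
\end{equation}
The state space $\Ha$ consists of the square integrable functions with mean zero. Here $\kappa>0$ is the viscosity, $\mathsf{u}(w)$ is the velocity field with vorticity $w$, $(e_k)$ is the real Fourier basis, $q_k\neq0$, and $W,B$ are independent standard Brownian motions. The set $\Ka\subset\mathbb{Z}^2\setminus\{0\}$ is finite and symmetric, generates $\mathbb{Z}^2$, and contains two vectors of different lengths. One may take $\Ka=\{\pm(1,0),\pm(1,1)\}$. The sensor $h:\Ha\to\RR^p$ is continuously differentiable with bounded derivative.

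Let $\pi^\mu_t$ be the conditional law of the signal at time $t$, given the observations so far, when the initial law is $\mu$. In practice $\mu$ is unknown and the filter is started from some other law $\nu$. The question is whether $\pi^\nu_t$ approaches $\pi^\mu_t$, and how fast.

For linear models the answer goes back to Kalman and Bucy \cite{kb61,bucy67}, and to Ocone and Pardoux \cite{op96} for non-Gaussian priors. Bishop and Del Moral \cite{bdm17}, whose article is our starting point, give a complete quantitative treatment under uniform observability and controllability. Recent work on the linear detectable case includes \cite{hps26,np26}. The argument of \cite{bdm17} rests on the Riccati equation, which has no nonlinear analogue.

Exponential rates for nonlinear filters were first obtained for uniformly mixing signals \cite{az97,dmg01}. They were later extended to signals whose transition kernels are locally bounded above and below, under additional conditions on the drift and the likelihood \cite{kv08,dfmp09,dglm10,gw17}. Other results use log-concavity \cite{whiteley21}, deterministic hyperbolic dynamics \cite{okb21}, or conditional Poincar\'e inequalities \cite{km24,mehta26}. None of these hypotheses is known to hold for (\ref{NS}).

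A second line of work, begun by Kunita \cite{kunita71}, asks whether the filter inherits the ergodicity of the signal. Van Handel showed that it does when the signal is ergodic in total variation and the observations are nondegenerate \cite{vh09}. He also showed that a trivial tail $\sigma$-field is not enough \cite{vh12}. Tong and van Handel \cite{tvh14} reached infinite-dimensional signals through a local mixing condition, which they verified for the Navier-Stokes equations when all determining modes are forced. These results give no rate. Their work is the closest to ours. On the other hand, Hairer and Mattingly \cite{hm06,hm08} proved that the signal in (\ref{NS}) mixes exponentially fast in a Wasserstein distance, and the mechanism was abstracted as the weak Harris theorem in \cite{hms11}. To our knowledge, it was not known whether the filter is stable in this hypoelliptic setting, with or without a rate.

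\subsection{Statement of the main results and paper organization}

Section \ref{sec-models} describes the general model and three conditions on it. Informally, they say the following.
\begin{itemize}
\item[(D)] Some observer tracks the signal with bounded mean error.
\item[(S)] Two copies of the model started close together can be coupled so that they get closer and produce the same observations.
\item[(C)] One copy can be steered towards another at a finite cost in likelihood.
\end{itemize}
Section \ref{sec-semigroups} studies a linear backward semigroup, which takes the place of the Kalman-Bucy semigroup of \cite{bdm17}. Section \ref{sec-contraction} proves the main result, whose precise form is Theorem \ref{main}.

\begin{theo}
Under {\rm (D)}, {\rm (S)} and {\rm (C)} there is $\beta>0$ such that, for any two priors $\mu,\nu$ that integrate the Lyapunov function in {\rm (D)},
$$
\limsup_{n\to\infty}\ n^{-1}\log\Vert\pi^\mu_n-\pi^\nu_n\Vert_d\leq-\beta\qquad\PP^\mu\mbox{-almost surely.}
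$$
\end{theo}

Section \ref{sec-applications} contains the applications. The first is made precise in Theorem \ref{harris}.

\begin{theo}
Suppose that a Markov chain satisfies the hypotheses of the weak Harris theorem for a metric $d$, and is observed through a $d$-Lipschitz sensor in Gaussian noise. Then its filter is exponentially stable. If the chain is geometrically ergodic and the sensor is bounded on the level sets of its Lyapunov function, the filter is exponentially stable in total variation.
\end{theo}

The second is proved in Section \ref{sec-NS}. Write $\WW$ for the Wasserstein distance on $\Ha$ with cost $1\wedge\Vert w-w'\Vert$.

\begin{theo}\label{NS-theo}
Consider the model (\ref{NS}). For every $\eta>0$ there are $c,\beta>0$ such that, for all priors $\mu,\nu$ and all $t\geq0$,
$$
\EE^\mu\,\WW(\pi^\mu_t,\pi^\nu_t)\leq c\,e^{-\beta t}\int e^{\eta\Vert w\Vert^2}\,(\mu+\nu)(dw).
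$$
\end{theo}

The sensor need not observe the unstable modes, and both priors may be point masses. Section \ref{sec-unstable} returns to unstable signals and to the setting of \cite{bdm17}. Unlike the constants of \cite{bdm17}, ours are not given in closed form, and we make no claim that they are sharp.

The proof borrows several ideas. Lemma \ref{LY} is a two-norm inequality of Doeblin-Fortet type, with the weighted distance of \cite{hms11}. Condition (C) is a generalised coupling in the sense of \cite{ks18}. Proposition \ref{decay} is a uniform relative of the zero-two laws used in \cite{vh09,tvh14}, and a backward map is also central to \cite{km24}. The new step is to combine these into a \emph{linear} contraction estimate for test functions centred by the filter. This turns forgetting without a rate into exponential forgetting.

\subsection{Some basic notation}

Let $E$ and $F$ be Polish spaces. Let $d\leq1$ be a metric on $E$ that is either continuous or equal to the discrete metric $1_{x\neq x'}$. For probability measures on $E$ we set
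$$
\Vert\mu-\nu\Vert_d:=\sup\left\{\mu(\phi)-\nu(\phi)~:~\phi\mbox{ Borel},\ |\phi(x)-\phi(x')|\leq d(x,x')\right\}.
$$
In both cases the supremum can be restricted to a fixed countable family of functions. By Kantorovich-Rubinstein duality, which holds for lower semicontinuous metrics \cite[Theorem 1.14]{villani}, it equals the infimum of $\EE\,d(X,X')$ over all couplings. For the discrete metric it is the total variation distance.

We abbreviate $(y_{s},\ldots,y_n)$ to $y_{s:n}$, and write $\lfloor a\rceil:=|a|\wedge1$. The letter $c$ denotes constants that may change between occurrences.

\section{Description of the models}\label{sec-models}

\subsection{The optimal filter}

Let $Q_n$, $n\geq0$, be Markov kernels from $E$ to $E\times F$. Under $\PP_{s,\mu}$ the state $X_s$ has law $\mu$ and, given the past, $(X_{n+1},Y_{n+1})$ has law $Q_n(X_n,\cdot)$ for every $n\geq s$. We write $\PP_{s,x}$ when $\mu=\delta_x$, and $\PP^\mu$ when $s=0$. Set $\Ya_n:=\sigma(Y_{1:n})$. A continuous-time model takes this form once time is cut into intervals: $Y_{n+1}$ is then the path of observation increments over one interval.

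By \cite[Proposition 7.27]{bs78} there are jointly measurable maps $\mathbb{B}_n$ such that $\mathbb{B}_n(\pi,y)$ is a conditional law of the state, given the observation $y$, under $\pi Q_n$. The filter is defined for every observation sequence by
$$
\pi^\nu_0=\nu,\qquad\pi^\nu_{n+1}=\mathbb{B}_n(\pi^\nu_n,Y_{n+1}).
$$
For each fixed $y_{1:s}$, the measure $\pi^\nu_n$ is then a conditional law of $X_n$ given $Y_{s+1:n}$ under $\PP_{s,\pi^\nu_s}$.

We call $y_{1:n}$ a \emph{history}, and a measurable function $\psi(y_{1:n},x)$ a \emph{function at time $n$}. The history is usually left out of the notation. For $s\leq n$, the backward semigroup maps functions at time $n$ to functions at time $s$:
$$
\Ta_{s,n}\psi\,(y_{1:s},x):=\EE_{s,x}\left[\psi(y_{1:s},Y_{s+1:n},X_n)\right].
$$

\subsection{Detectability, stabilisability and controllability conditions}

\textbf{Standing Assumption.} \emph{The following three conditions hold in Sections \ref{sec-semigroups} and \ref{sec-contraction}.}

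\medskip\noindent\textbf{(D)} \emph{There are finite functions $V_n\geq1$ at each time $n$, and constants $\gamma<1$ and $K$, such that $\Ta_{n,n+1}V_{n+1}\leq\gamma V_n+K$.}

\medskip\noindent With these functions we define $\wdist_n(x,x'):=\left[d(x,x')\,(V_n(x)+V_n(x'))\right]^{1/2}$. Note that $d\leq\wdist_n$.

\medskip\noindent\textbf{(S)} \emph{There are constants $\alpha<1$ and $L$ such that, for all $n$ and whenever $d(x,x')<1$, the laws $Q_n(x,\cdot)$ and $Q_n(x',\cdot)$ have a coupling $(X,Y),(X',Y')$ with}
$$
\EE\left[d(X,X')\,1_{Y=Y'}\right]\leq\alpha\,d(x,x')\qquad\mbox{\emph{and}}\qquad\PP(Y\neq Y')\leq L\,d(x,x').
$$

\noindent\textbf{(C)} \emph{For all $R,\epsilon>0$ there are an integer $k\geq1$ and a constant $M$ with the following property. Take any time $s$, any history $y_{1:s}$, and any $x,x'$ with $V_s(x),V_s(x')\leq R$. Then there are random variables $(X,X',Y)\in E\times E\times F^k$ and an event $G$ such that:}
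\begin{itemize}
\item \emph{$(X,Y)$ has the law of $(X_{s+k},Y_{s+1:s+k})$ under $\PP_{s,x}$;}
\item \emph{$\PP(G)\geq1-\epsilon$, and $\wdist_{s+k}(X,X')\leq\epsilon$ on $G$, for the history $(y_{1:s},Y)$;}
\item \emph{$\PP\left(G\cap\{(X',Y)\in\cdot\}\right)\leq M\,\PP_{s,x'}\left((X_{s+k},Y_{s+1:s+k})\in\cdot\right)$.}
\end{itemize}

For an ergodic signal, $V_n$ is an ordinary Lyapunov function. For an unstable signal, it measures the distance from $x$ to an observer computed from the history. Condition (S) is empty for the discrete metric.

Set $\overline{K}:=1+K/(1-\gamma)$. Iterating (D) gives
\begin{equation}\label{drift}
\Ta_{s,n}V_n\leq\gamma^{n-s}V_s+\overline{K}-1\leq\overline{K}\,V_s.
\end{equation}
Constants in the next two sections depend only on $(\gamma,K,\alpha,L)$ and on the map $(R,\epsilon)\mapsto(k,M)$. These data are unchanged if the model is restarted at time $s$ with a frozen history.

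\section{Backward semigroups}\label{sec-semigroups}

\subsection{Regularity estimates}

For a function $\psi$ at time $n$ we set
$$
|\psi|_0:=\sup\frac{|\psi(x)|}{\sqrt{V_n(x)}},\qquad|\psi|_1:=\sup\frac{|\psi(x)-\psi(x')|}{\wdist_n(x,x')},\qquad\Vert\psi\Vert:=|\psi|_0\vee|\psi|_1.
$$
The suprema run over all states and all histories, and the two terms in the numerator of $|\psi|_1$ share the same history. No regularity in the history is required. In particular, multiplication by a function of the history that is bounded by one does not increase these norms.

\begin{lem}\label{LY}
There is $C_0\geq1$ such that for all $s\leq n$,
\begin{equation}\label{LY-eq}
|\Ta_{s,n}\psi|_0\leq C_0\,|\psi|_0\qquad\mbox{and}\qquad|\Ta_{s,n}\psi|_1\leq C_0\left(\alpha^{(n-s)/2}|\psi|_1+|\psi|_0\right).
\end{equation}
Moreover, for every event $A$ determined by $Y_{s+1},Y_{s+2},\ldots$,
\begin{equation}\label{TV}
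|\PP_{s,x}(A)-\PP_{s,x'}(A)|\leq C_0\,d(x,x').
\end{equation}
\end{lem}

\begin{proof}
Put $a=|\psi|_0$, $\psi_t=\Ta_{t,n}\psi$ and $v_t=\Ta_{t,n}V_n$. Jensen's inequality gives $|\psi_t|\leq a\sqrt{v_t}$. Let $b_t$ be the best constant in
$$
|\psi_t(x)-\psi_t(x')|\leq b_t\left[d(x,x')\,(v_t(x)+v_t(x'))\right]^{1/2},
$$
so that $b_n=|\psi|_1$. For pairs with $d(x,x')=1$ the constant $\sqrt2\,a$ will do. For the other pairs we use the coupling in (S), and apply the Cauchy-Schwarz inequality separately on $\{Y=Y'\}$ and on $\{Y\neq Y'\}$. This gives the constant $\sqrt\alpha\,b_{t+1}+\sqrt{2L}\,a$. Hence
$$
b_t\leq\sqrt\alpha\,b_{t+1}+\sqrt{2(L+1)}\,a.
$$
Iterating, and using $v_s\leq\overline{K}V_s$, proves (\ref{LY-eq}).

For (\ref{TV}) it is enough to treat events determined by $Y_{s+1:n}$. Let $l_t$ be the $d$-Lipschitz constant of $\Ta_{t,n}1_A$. Then $l_n=0$, and (S) gives $l_t\leq1\vee(\alpha\,l_{t+1}+L)$. Thus $l_s\leq(1+L)/(1-\alpha)$.
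\end{proof}

\subsection{Comparison of observation laws}

\begin{lem}\label{contig}
For all $R,\epsilon>0$ there is $M'$ such that, if $V_0(x)\leq R$ and $\nu(V_0)\leq R$, then
$$
\PP^{\delta_x}(A)\leq\epsilon+M'\,\PP^\nu(A)\qquad\mbox{for all }A\in\Ya_\infty.
$$
In particular, all the laws $\PP^\mu$ have the same null sets in $\Ya_\infty$.
\end{lem}

\begin{proof}
Use (C) with the parameters $(2R,\epsilon')$, and suppose that $V_0(x')\leq2R$. Let $p(y,z)$ be the probability of $A$ given $Y_{1:k}=y$ and $X_k=z$. By (\ref{TV}),
$$
\PP^{\delta_x}(A)=\EE\,p(Y,X)\leq\epsilon'+C_0\epsilon'+\EE\left[1_G\,p(Y,X')\right]\leq(1+C_0)\,\epsilon'+M\,\PP^{\delta_{x'}}(A).
$$
Now average over $x'$, using $\nu(V_0\leq2R)\geq1/2$. For the last assertion, take $\nu$ to be a point mass and let $\epsilon\to0$. This shows that the laws $\PP^{\delta_x}$ have common null sets, and hence so do their mixtures.
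\end{proof}

\subsection{Uniform decay of centred functions}

Fix a prior $\nu$ and write $\pi_n=\pi^\nu_n$. We call a function $\psi$ at time $n$, with $\Vert\psi\Vert<\infty$, \emph{centred} if $\pi_n(\psi)=0$ for every history with $\pi_n(V_n)<\infty$. Multiplication by a bounded function of the history preserves this property. So does $\Ta_{s,n}$. Indeed, if $\pi_s(V_s)<\infty$, then $\pi_n(V_n)<\infty$ almost surely under $\PP_{s,\pi_s}$, and
$$
\pi_s(\Ta_{s,n}\psi)=\EE_{s,\pi_s}\left[\pi_n(\psi)\right]=0.
$$

\begin{prop}\label{decay}
For all $R,\epsilon>0$ there is $m_0$ with the following property. Let $n-s\geq m_0$, and let $\psi$ be a centred function at time $n$ with $\Vert\psi\Vert\leq1$. Then, for every history with $\pi_s(V_s)\leq R$ and every $x$,
$$
|\Ta_{s,n}\psi(x)|\leq\epsilon\sqrt{V_s(x)}.
$$
\end{prop}

\begin{proof}
By (\ref{drift}) we have $|\Ta_{s,n}\psi|^2\leq\gamma^{n-s}V_s+\overline{K}$. This settles the case $V_s(x)\geq2\overline{K}/\epsilon^2$. After enlarging $R$ and restarting the model at time $s$, we may therefore assume that $s=0$, $\nu(V_0)\leq R$ and $V_0(x)\leq R$. We must show that $\Ta_{0,n}\psi(x)\to0$ as $n\to\infty$. All limits below are uniform in $x$, $\nu$, $\psi$ and the model.

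Let $u_t(z)$ be the integral of $\psi$ against the filter at time $n$ that starts from $\delta_z$ at time $t$. We set it to zero where the integral is undefined. It is a measurable function of $z$ and $Y_{1:n}$. Under $\PP_{t,z}$ it is the conditional expectation of $\psi(X_n)$ given $Y_{t+1:n}$.

Put $\mu=(\delta_x+\nu)/2$ and $R_1=R+\overline{K}$, so that $\EE^\mu V_t(X_t)\leq R_1$ for every $t$. By the Markov property,
$$
U_t:=u_t(X_t)=\EE^\mu\left[\psi(X_n)~|~X_{0:t},Y_{1:n}\right].
$$
This is a martingale in $t$, and $\EE^\mu U_n^2\leq R_1$. Its increments are orthogonal. Hence, for each $k\leq n$, there is $t\leq n-k$ with
\begin{equation}\label{pigeon}
\EE^\mu\left[(U_{t+k}-U_t)^2\right]\leq R_1/\lfloor n/k\rfloor.
\end{equation}

\emph{Step 1: continuity in the state.} We claim that, at any time $r\leq n$ and for any history,
\begin{equation}\label{cont}
\EE_{r,z}\lfloor u_r(z)-u_r(z')\rceil\leq C_1\,\wdist_r(z,z').
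\end{equation}
Let $p$ and $p'$ be the densities of $Y_{r+1:n}$ under $\PP_{r,z}$ and $\PP_{r,z'}$, with respect to a common measure. Write $u=u_r(z)$ and $u'=u_r(z')$. The function $\mathrm{sign}(up-u'p')\,\psi$ has norm at most one. Applying (\ref{LY-eq}) to it gives
$$
\int|up-u'p'|\leq2C_0\,\wdist_r(z,z').
$$
Next, we have the pointwise inequality
$$
|u-u'|\,(p\wedge p')\leq|up-u'p'|+|u|\,(p-p')^++|u'|\,(p'-p)^+.
$$
By (\ref{TV}), $\int(p-p')^+=\int(p'-p)^+\leq C_0\,d(z,z')$. By (\ref{drift}), $\int u^2p\leq\overline{K}V_r(z)$, and similarly for $u'$. The Cauchy-Schwarz inequality therefore bounds the integrals of the last two terms by a multiple of $\wdist_r(z,z')$. Since $p=p\wedge p'+(p-p')^+$, this proves (\ref{cont}).

\emph{Step 2: comparison of distant states.} Fix $R_2$ and $\epsilon'$, let $(k,M)$ be the corresponding constants in (C), and choose $t$ as in (\ref{pigeon}). For a given history at time $t$, put
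$$
e(z):=\EE_{t,z}\lfloor u_{t+k}(X_{t+k})-u_t(z)\rceil.
$$
Suppose that $V_t(z),V_t(z')\leq R_2$. Take $(X,X',Y)$ and $G$ from (C), and draw the observations after time $t+k$ from $\PP_{t+k,X}$. The whole sequence $Y_{t+1:n}$ then has its law under $\PP_{t,z}$. Decompose
$$
u_t(z)-u_t(z')=\left[u_t(z)-u_{t+k}(X)\right]+\left[u_{t+k}(X)-u_{t+k}(X')\right]+\left[u_{t+k}(X')-u_t(z')\right].
$$
We estimate the mean of $1_G\lfloor\cdot\rceil$ for each bracket.
\begin{itemize}
\item The first contributes at most $e(z)$.
\item The second contributes at most $C_1\epsilon'$, by (\ref{cont}).
\item For the third, we draw the later observations from $\PP_{t+k,X'}$ instead. By (\ref{TV}) this changes the mean by at most $C_0\epsilon'$. The domination in (C) bounds the new mean by $Me(z')$.
\end{itemize}
It follows that
$$
\EE_{t,z}\lfloor u_t(z)-u_t(z')\rceil\leq(1+C_0+C_1)\,\epsilon'+e(z)+Me(z').
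$$
Integrate both $z$ and $z'$ against $\pi^\mu_t$, and then average over the history. Pairs outside the level set have total mass at most $2R_1/R_2$. Also $\EE^\mu\pi^\mu_t(e)=\EE^\mu\lfloor U_{t+k}-U_t\rceil$. We obtain
\begin{equation}\label{replica}
\EE^\mu\int\lfloor U_t-u_t(z')\rceil\,\pi^\mu_t(dz')\leq\frac{2R_1}{R_2}+(1+C_0+C_1)\,\epsilon'+(1+M)\left(\frac{R_1}{\lfloor n/k\rfloor}\right)^{1/2}.
\end{equation}
Here $R_2$ and $\epsilon'$ are arbitrary, and $(k,M)$ does not depend on $n$. So the left-hand side tends to zero as $n\to\infty$, for a suitable choice of $t$.

\emph{Step 3: conclusion.} Let $\theta$ be the smallest median of $u_t(\cdot)$ under $\pi^\mu_t$. It is $\Ya_n$-measurable, and $\lfloor U_t-\theta\rceil$ is at most twice the inner integral in (\ref{replica}). Let $\theta_b$ be its truncation to $[-b,b]$, where $b\geq1$. Then
$$
\EE^\mu|U_t-\theta_b|\leq R_1/b+2b\,\EE^\mu\lfloor U_t-\theta\rceil.
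$$
Put $\overline{u}=\EE^\mu[\psi(X_n)|\Ya_n]$. The martingale property and Jensen's inequality give
$$
\EE^\mu|U_0-\overline{u}|\leq\EE^\mu|U_t-\overline{u}|\leq2\,\EE^\mu|U_t-\theta_b|.
$$
Letting $n\to\infty$ and then $b\to\infty$, we find that $\EE^\mu|U_0-\overline{u}|\to0$. Since $\PP^\mu=(\PP^{\delta_x}+\PP^\nu)/2$, the same limit holds under $\PP^{\delta_x}$ and under $\PP^\nu$.

Because $\psi$ is centred, $\EE^\nu[U_0|\Ya_n]=0$, and therefore $\EE^\nu|\overline{u}|\to0$. By Lemma \ref{contig}, $\overline{u}\to0$ in $\PP^{\delta_x}$-probability. Hence $U_0\to0$ in $\PP^{\delta_x}$-probability. Finally $\EE^{\delta_x}U_0^2\leq R_1$, so $\Ta_{0,n}\psi(x)=\EE^{\delta_x}U_0\to0$.
\end{proof}

\section{Contraction of the filter flow}\label{sec-contraction}

\begin{theo}\label{main}
There are $c,\beta>0$ with the following property. For every prior $\nu$ with $\nu(V_0)<\infty$ there are events $\Omega_n\in\Ya_n$ such that, for all $n$ and every prior $\mu$,
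\begin{equation}\label{main-eq}
\PP^\nu(\Omega_n^c)\leq c\,\nu(V_0)\,e^{-\beta n}\qquad\mbox{and}\qquad\EE^\mu\left[1_{\Omega_n}\Vert\pi^\mu_n-\pi^\nu_n\Vert_d\right]\leq c\,\mu(V_0)\,e^{-\beta n}.
\end{equation}
In particular,
\begin{equation}\label{main-mean}
\EE^\nu\Vert\pi^{\delta_{X_0}}_n-\pi^\nu_n\Vert_d\leq2c\,\nu(V_0)\,e^{-\beta n},
\end{equation}
and, whenever $\mu(V_0)<\infty$,
\begin{equation}\label{main-as}
\limsup_{n\to\infty}\ n^{-1}\log\Vert\pi^\mu_n-\pi^\nu_n\Vert_d\leq-\beta\qquad\PP^\mu\mbox{-almost surely.}
\end{equation}
\end{theo}

\begin{proof}
Set $C_2=2C_0$, so that $\Vert\Ta_{s,n}\psi\Vert\leq C_2\Vert\psi\Vert$ for all $s\leq n$. Set also
$$
\Lambda=(4C_2)^2,\qquad R=8\overline{K}^2,\qquad\epsilon=1/\Lambda.
$$
Choose $m\geq m_0(R,\epsilon)$ so large that $C_2\,\alpha^{m/2}\leq1/\Lambda$ and $\gamma^{2m}\leq1/(8\overline{K})$. We cut time into blocks with endpoints $t_j=2mj$ and midpoints $s_j=t_j+m$. With $J=\lfloor n/(2m)\rfloor$, define
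$$
\xi_j=\pi_{s_j}(V_{s_j}),\qquad\chi_j=1_{\xi_j\leq R},\qquad N=\sum_{0\leq j<J}\chi_j,\qquad\Omega_n=\{N\geq J/2\}.
$$

\emph{Contraction over one block.} Let $\psi$ be a centred function at time $t_{j+1}$, and put $\Psi=\chi_j\,\Ta_{s_j,t_{j+1}}\psi$. Proposition \ref{decay} gives $|\Psi|_0\leq\Vert\psi\Vert/\Lambda$, and Lemma \ref{LY} gives $|\Psi|_1\leq C_2\Vert\psi\Vert$. Applying Lemma \ref{LY} again over the first half of the block, we get
$$
\Vert\Ta_{t_j,t_{j+1}}(\chi_j\psi)\Vert=\Vert\Ta_{t_j,s_j}\Psi\Vert\leq C_0\left(C_2\,\alpha^{m/2}+1/\Lambda\right)\Vert\psi\Vert\leq(C_2/\Lambda)\,\Vert\psi\Vert.
$$
Since $\Lambda^{\chi_j}=1+(\Lambda-1)\chi_j$, it follows that
$$
\Vert\Ta_{t_j,t_{j+1}}(\Lambda^{\chi_j}\psi)\Vert\leq2C_2\Vert\psi\Vert.
$$
The function on the left is again centred, so this estimate can be iterated backwards in time. For every centred $\psi$ at time $n$ we obtain
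\begin{equation}\label{iter}
\Vert\Ta_{0,n}(\Lambda^N\psi)\Vert\leq C_2\,(2C_2)^J\,\Vert\psi\Vert.
\end{equation}

\emph{Choice of the test function.} From the countable family that defines $\Vert\cdot\Vert_d$, select a function $\phi$, measurably in the history, such that
$$
\pi^\mu_n(\phi)-\pi^\nu_n(\phi)\geq\tfrac12\Vert\pi^\mu_n-\pi^\nu_n\Vert_d.
$$
The function $\psi=1_{\Omega_n}\Lambda^{-N}(\phi-\pi^\nu_n(\phi))$ is centred, and $\Vert\psi\Vert\leq\Lambda^{-J/2}=(4C_2)^{-J}$. Thus (\ref{iter}) yields
$$
\EE^\mu\left[1_{\Omega_n}\left(\pi^\mu_n(\phi)-\pi^\nu_n(\phi)\right)\right]=\mu\left(\Ta_{0,n}(\Lambda^N\psi)\right)\leq C_2\,2^{-J}\,\mu(V_0).
$$
This is the second estimate in (\ref{main-eq}), with $\beta=\log2/(2m)$.

\emph{Probability of $\Omega_n$.} By (\ref{drift}), and because $\xi_j\geq1$,
$$
\EE^\nu\left[\xi_{j+1}~|~\Ya_{s_j}\right]\leq\gamma^{2m}\xi_j+\overline{K}-1\leq\lambda_j\,\xi_j,
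$$
where $\lambda_j=\overline{K}$ if $\chi_j=1$ and $\lambda_j=1/(4\overline{K})$ if $\chi_j=0$. So $\xi_j\prod_{i<j}\lambda_i^{-1}$ is a nonnegative supermartingale, with mean at most $\overline{K}\nu(V_0)$. On $\Omega_n^c$, its value at $j=J$ is at least $\overline{K}^{-N}(4\overline{K})^{J-N}\geq2^J$. Hence $\PP^\nu(\Omega_n^c)\leq\overline{K}\,2^{-J}\nu(V_0)$, and (\ref{main-eq}) is proved.

To get (\ref{main-mean}), take $\mu=\delta_x$ and integrate against $\nu(dx)$. For (\ref{main-as}), the Borel-Cantelli lemma shows that $\Omega_n$ occurs for all large $n$, almost surely under $\PP^\nu$. By Lemma \ref{contig} the same is true under $\PP^\mu$. A second use of the Borel-Cantelli lemma, with the second estimate in (\ref{main-eq}), completes the proof.
\end{proof}

\section{Stability of ergodic and unstable signal models}\label{sec-applications}

\subsection{Signals of Harris type}

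We first explain how Gaussian observation noise produces the domination required in (C). Suppose that the observations are $Y_j=h(X_j)+\zeta_j$, with $\zeta_j$ independent standard Gaussian vectors, or that $dY_t=h(X_t)\,dt+dB_t$. In both cases the noise is independent of the signal. For two signal paths over $k$ steps, let $D^2$ denote the sum, or the time integral, of $|h(X)-h(X')|^2$.

\begin{lem}\label{gauss}
Take any coupling $(X,X')$ of the signal paths over $k$ steps, with initial laws $\mu$ and $\nu$, and generate $Y$ from $X$. For each $a>0$ there is an event $G_a$ such that
$$
\PP(G_a^c)\leq\PP(D^2>a)+e^{-a/8}\qquad\mbox{and}\qquad\PP\left(G_a\cap\{(X',Y)\in\cdot\}\right)\leq e^a\,\PP^\nu\left((X,Y)\in\cdot\right).
$$
If the Standing Assumption holds, then for every $A\in\Ya_\infty$,
\begin{equation}\label{poly}
\PP^\mu(A)\leq\PP(D^2>a)+e^{-a/8}+C_0\,\EE\,d(X_k,X'_k)+e^a\,\PP^\nu(A).
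\end{equation}
\end{lem}

\begin{proof}
Let $Z(X,Y)$ be the likelihood of $Y$ relative to pure noise, and put $G_a=\{Z(X,Y)\leq e^aZ(X',Y)\}$. The domination is immediate. Given the two paths, $\log(Z(X,Y)/Z(X',Y))$ is Gaussian with mean $D^2/2$ and variance $D^2$. This gives the bound on $\PP(G_a^c)$. Inequality (\ref{poly}) now follows from (\ref{TV}), as in the proof of Lemma \ref{contig}.
\end{proof}

Any coupling of the states at time $k$ extends to a coupling of the paths: draw each path from its conditional law given its endpoint. We use this below without further comment.

\begin{theo}\label{harris}
Let the signal be a Markov chain with kernel $P$. Suppose that, for a finite function $V\geq1$ and constants $\gamma,\alpha<1$ and $K$:
\begin{itemize}
\item[(i)] $PV\leq\gamma V+K$;
\item[(ii)] $\Vert\delta_xP-\delta_{x'}P\Vert_d\leq\alpha\,d(x,x')$ whenever $d(x,x')<1$;
\item[(iii)] $\Vert\delta_xP^k-\delta_{x'}P^k\Vert_d\to0$ as $k\to\infty$, uniformly for $x,x'$ in each set $\{V\leq R\}$.
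\end{itemize}
Let $Y_j=h(X_j)+\zeta_j$, where $h$ is bounded on each set $\{V\leq R\}$ and $1\wedge|h(x)-h(x')|\leq L\,d(x,x')$. Then the conclusions of Theorem \ref{main} hold with $V_n=V$. If $h$ is bounded, there are also $c',\beta'>0$ such that, for all priors,
$$
\EE^\mu\Vert\pi^\mu_n-\pi^\nu_n\Vert_d\leq c'\,(\mu(V)+\nu(V))\,e^{-\beta'n}.
$$
\end{theo}

\begin{proof}
Condition (D) is (i). For (S), couple the states optimally and then couple the two Gaussian observations maximally. They differ with conditional probability at most $1\wedge|h(X)-h(X')|$.

For (C), couple the states optimally at time $k$. By (i), (iii) and the Cauchy-Schwarz inequality, $\EE\,\wdist_k(X_k,X'_k)\to0$ uniformly on $\{V\leq R\}$. Fix $k$ so large that $\wdist_k>\epsilon$ has probability at most $\epsilon/2$. For this $k$, the variable $D^2$ is tight uniformly on $\{V\leq R\}$, by (i) and the assumption on $h$. Lemma \ref{gauss}, with $a$ large, then gives (C).

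Now let $h$ be bounded, so that $D^2\leq a_0k$ for some $a_0>0$. Apply (\ref{main-eq}) to the same signal with constant observations. This shows that $\Vert\mu P^k-\nu P^k\Vert_d$ is at most $c\,(\mu(V)+\nu(V))$ times an exponentially decaying function of $k$. Use (\ref{poly}) with $A=\Omega_n^c$, $a=a_0k$ and $k=\lceil\beta n/(2a_0)\rceil$. It shows that $\PP^\mu(\Omega_n^c)$ decays exponentially, with a prefactor $c\,(\mu(V)+\nu(V))$. Together with (\ref{main-eq}), this proves the last assertion.
\end{proof}

By the weak Harris theorem \cite[Theorem 4.8]{hms11}, condition (iii) follows from (i), (ii) and the $d$-smallness of a sufficiently large level set of $V$. For the discrete metric, (ii) and the Lipschitz condition on $h$ hold automatically, and (i) and (iii) hold for every $V$-uniformly ergodic chain. In this case Theorem \ref{harris} supplies an exponential rate for the stability theorem of \cite{vh09}.

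\subsection{The stochastic Navier-Stokes equations}\label{sec-NS}

Let $P_t$ be the semigroup of the signal in (\ref{NS}), and let $J_t$ be the derivative of $w_t$ with respect to $w_0=w$. For $\eta>0$, let $\rho_\eta(w,w')$ be the infimum of $\int_0^1e^{\eta\Vert\ell(r)\Vert^2}\Vert\dot\ell(r)\Vert\,dr$ over paths $\ell$ from $w$ to $w'$. We use four results of Hairer and Mattingly. The first two are from \cite[Lemma 4.10]{hm06}, and the last two are from \cite[Theorem 3.4 and Section 5]{hm08}.

\begin{itemize}
\item[(N1)] There are $\eta_0,\mathcal{E}_0,c>0$ such that, for $0<\eta\leq\eta_0$ and $s\geq0$,
$$
\EE\exp\Big(\eta\sup_{t\geq s}\Big[\Vert w_t\Vert^2+\kappa\int_s^t\Vert\nabla w_r\Vert^2dr-\mathcal{E}_0(t-s)\Big]\Big)\leq c\,\exp\left(\eta\,e^{-\kappa s}\Vert w\Vert^2\right).
$$
\item[(N2)] For every $\epsilon>0$, $\Vert J_t\Vert\leq\exp\big(\epsilon\int_0^t\Vert\nabla w_r\Vert^2dr+c_\epsilon t\big)$.
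\item[(N3)] For all $\eta,\epsilon,\tau>0$ there is $c_{\eta,\epsilon,\tau}$ such that, for Fr\'echet differentiable $\phi$,
$$
\Vert\nabla P_\tau\phi(w)\Vert\leq e^{\eta\Vert w\Vert^2}\left(c_{\eta,\epsilon,\tau}\sqrt{P_\tau(\phi^2)(w)}+\epsilon\sqrt{P_\tau(\Vert\nabla\phi\Vert^2)(w)}\right).
$$
\item[(N4)] For each sufficiently small $\eta>0$ there are $c,\lambda>0$ such that the $1$-Wasserstein distance associated with $\rho_\eta$ satisfies $\rho_\eta(\mu P_t,\nu P_t)\leq c\,e^{-\lambda t}\rho_\eta(\mu,\nu)$.
\end{itemize}

Estimate (N3) is only needed from \cite{hm08} with $\tau=1$. The general case follows because $\tau w_{\tau t}$ solves an equation of the same form, with viscosity $\tau\kappa$ and amplitudes $\tau^{3/2}q_k$.

\begin{proof}[Proof of Theorem \ref{NS-theo}]
Choose $\eta_1\leq(\eta/2)\wedge(\eta_0/6)$ small enough for (N4). Put
$$
V(w)=e^{\eta_1\Vert w\Vert^2},\qquad\rho=\rho_{\eta_1},\qquad d=1\wedge(\rho/\delta),
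$$
where $\delta\leq1$ is chosen below. Then $\WW\leq\Vert\cdot\Vert_d$. Joining two points through the origin shows that $\rho(w,w')\leq c\,(V(w)^2+V(w')^2)$.

Fix $\upsilon_0>1$ with $e^{-\kappa(\upsilon_0-1)}\leq1/6$, and cut time into steps of length $\upsilon\in[\upsilon_0,2\upsilon_0]$. All constants will be uniform in $\upsilon$. Every $t\geq\upsilon_0$ is a multiple of some such $\upsilon$, and the theorem is trivial for $t<\upsilon_0$. So it is enough to consider the times $n\upsilon$. Let $Q$ denote the kernel of one step.

\emph{Condition {\rm (D)}.} By (N1), $P_\upsilon V\leq c\,V^{1/6}\leq V/2+K$.

\emph{Condition {\rm (S)}.} By (N1) and (N2) we have $\EE\sup_{t\leq\upsilon}\Vert J_t\Vert^2\leq c\,V(w)$ and $\EE\sup_{\upsilon-1\leq t\leq\upsilon}V(w_t)^6\leq c\,V(w)$. Hence
\begin{equation}\label{moment}
\EE\Big[\sup_{t\leq\upsilon}\Vert J_t\Vert\ \sup_{\upsilon-1\leq t\leq\upsilon}V(w_t)^3\Big]\leq c\,V(w).
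\end{equation}
Let $\psi(y,w)$ be measurable, and continuously differentiable in $w$, with $|\psi|\leq1$ and $\Vert\nabla_w\psi\Vert\leq b\,V^2$. We estimate the gradient of $Q\psi$.

Let $\overline{\EE}$ denote expectation when $Y$ is a Brownian motion independent of the signal, and set
$$
Z_t=\exp\Big(\int_0^th(w_r)\cdot dY_r-\frac12\int_0^t|h(w_r)|^2dr\Big).
$$
Take $\tau\in(0,1]$ and put $s=\upsilon-\tau$. By Girsanov's theorem and the Markov property,
\begin{equation}\label{split}
Q\psi(w)=\overline{\EE}\left[Z_s\,\big(P_\tau\psi(Y,\cdot)\big)(w_s)\right]+\overline{\EE}\left[(Z_\upsilon-Z_s)\,\psi(Y,w_\upsilon)\right].
\end{equation}
Conditionally on the signal path, elementary Gaussian calculations give
\begin{itemize}
\item $Z_s$ has mean one;
\item $|Z_\upsilon-Z_s|$ has mean at most $(\int_s^\upsilon|h(w_r)|^2dr)^{1/2}$;
\item the derivative of $Z_t$ with respect to $w$, in a unit direction, has mean absolute value at most $\Vert\nabla h\Vert_\infty(\int_0^t\Vert J_r\Vert^2dr)^{1/2}$.
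\end{itemize}
We now differentiate (\ref{split}) in $w$. The bounds below are locally uniform in $w$, so they can be integrated along paths by Fubini's theorem. There are three kinds of terms.

The terms in which $Z_s$ or $Z_\upsilon$ is differentiated contribute at most $c\,V(w)$, by (\ref{moment}).

Next, (N1) gives $P_\tau(V^4)\leq c\,V^4$ uniformly in $\tau$. So (N3) implies, for every $y$,
$$
\Vert\nabla P_\tau\psi(y,\cdot)\Vert\leq(c_{\epsilon,\tau}+c\,\epsilon\,b)\,V^3.
$$
By (\ref{moment}), the term in which $P_\tau\psi$ is differentiated contributes at most $(c_{\epsilon,\tau}+c\,\epsilon\,b)\,V(w)$, with new constants.

Finally $|h|\leq c\,V$. By (\ref{moment}) once more, the term in which $\psi(Y,w_\upsilon)$ is differentiated contributes at most $c\,\sqrt\tau\,b\,V(w)$. Altogether,
\begin{equation}\label{grad}
|Q\psi(w)-Q\psi(w')|\leq\left(c_{\epsilon,\tau}+c\,(\epsilon+\sqrt\tau)\,b\right)\rho(w,w'),
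\end{equation}
where $c$ does not depend on $\epsilon$, $\tau$ or $b$.

Consider the lower semicontinuous metric on pairs $(y,w)$ that equals $d(w,w')$ if $y=y'$, and equals $1$ otherwise. Let $\psi$ be measurable and $1$-Lipschitz for this metric. After adding a constant, $|\psi|\leq1$. Compose $\psi(y,\cdot)$ with the projection on the first $N$ Fourier modes, and mollify in these modes at scale $1/N$. The resulting functions converge pointwise to $\psi$, and their gradients are bounded by
$$
\delta^{-1}e^{\eta_1(\Vert w\Vert+1)^2}\leq\delta^{-1}e^{2\eta_1}V(w)^2.
$$
So (\ref{grad}) holds for $\psi$, with $b=e^{2\eta_1}/\delta$. Choose $\epsilon$ and $\tau$ so that $c\,(\epsilon+\sqrt\tau)\,e^{2\eta_1}\leq1/4$, and then $\delta$ so that $\delta\,c_{\epsilon,\tau}\leq1/4$. When $d(w,w')<1$, the right-hand side of (\ref{grad}) is now at most $d(w,w')/2$. By Kantorovich-Rubinstein duality there is a coupling of $Q(w,\cdot)$ and $Q(w',\cdot)$ with
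$$
\EE\left[d(X,X')\,1_{Y=Y'}\right]+\PP(Y\neq Y')\leq d(w,w')/2.
$$
This is (S).

\emph{Condition {\rm (C)} and conclusion.} Put $V_*=\mu(V^2)+\nu(V^2)$. Couple the signals at time $k\upsilon$ using (N4), and extend the coupling to paths. We have $D^2\leq c\int_0^{k\upsilon}(\Vert\nabla w_r\Vert^2+\Vert\nabla w'_r\Vert^2)\,dr$. Hence (N4), (N1) and Markov's inequality provide $a_0,\lambda'>0$ such that
\begin{equation}\label{window}
\EE\,d(w_{k\upsilon},w'_{k\upsilon})+\PP(D^2>a_0k)\leq c\,V_*\,e^{-\lambda'k}.
\end{equation}
For point masses in $\{V\leq R\}$, (\ref{window}) and (D) give $\EE\,\wdist_k\to0$ uniformly. Lemma \ref{gauss} with $a=a_0k$ then yields (C).

Theorem \ref{main} therefore applies. Use (\ref{poly}) and (\ref{window}) with $A=\Omega_n^c$, $a=a_0k$ and $k=\lceil\beta n/(2a_0)\rceil$. This gives $\PP^\mu(\Omega_n^c)\leq c\,V_*e^{-\beta'n}$ for some $\beta'>0$. Adding the second estimate in (\ref{main-eq}) completes the proof, since $V^2\leq e^{\eta\Vert w\Vert^2}$.
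\end{proof}

One consequence is that a finite window of data suffices, uniformly in time.

\begin{cor}
Let $0<\eta\leq\eta_0$, and let $\mu$ and $\nu$ integrate $e^{\eta\Vert w\Vert^2}$. Let $\pi^\nu_{t-r,t}$ be the filter that is started from $\nu$ at time $t-r$ and uses only the observation increments on $[t-r,t]$. Then there is a constant $c(\mu,\nu)$ such that, for all $r\geq0$,
$$
\sup_{t\geq r}\ \EE^\mu\,\WW(\pi^\mu_t,\pi^\nu_{t-r,t})\leq c(\mu,\nu)\,e^{-\beta r}.
$$
\end{cor}

\begin{proof}
Condition on the observations up to time $t-r$, and apply Theorem \ref{NS-theo} to the priors $\pi^\mu_{t-r}$ and $\nu$. By (N1), the mean of $\pi^\mu_{t-r}(e^{\eta\Vert\cdot\Vert^2})$ is bounded uniformly in $t-r$.
\end{proof}

\subsection{Unstable time-varying signals}\label{sec-unstable}

We end with a model in $\RR^r$ whose signal need not have an invariant measure:
$$
dX_t=\left(A_tX_t+\Sigma\,f_t(X_t)\right)dt+\Sigma\,dW_t,\qquad dY_t=\left(C_tX_t+g_t(X_t)\right)dt+dB_t.
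$$
The matrices $A_t$ and $C_t$ are bounded, and $\Sigma$ may be singular. The functions $f_t$ and $g_t$ are bounded and Lipschitz, uniformly in time. Their size is arbitrary.

\begin{theo}
Suppose that there are bounded gains $\Gamma_t$ and $\Theta_t$ for which $A_t-\Gamma_tC_t$ and $A_t+\Sigma\Theta_t$ generate uniformly exponentially stable linear systems. Then there is a step length $\upsilon$ such that the conclusions of Theorem \ref{main} hold at the times $n\upsilon$, for the metric $1\wedge|x-x'|$ and with $V_0(x)=1+|x|$.
\end{theo}

\begin{proof}
Choose $\upsilon$ so large that both linear systems contract by a factor of $1/4$ over any interval of length $\upsilon$. Let $d=1\wedge(|x-x'|/\delta)$, where $\delta\leq1$. Define the observer
$$
d\widehat{X}_t=A_t\widehat{X}_t\,dt+\Gamma_t\,(dY_t-C_t\widehat{X}_t\,dt),\qquad\widehat{X}_0=0,
$$
and put $V_n(x)=1+|x-\widehat{X}_{n\upsilon}|$. The error $X_t-\widehat{X}_t$ solves a linear equation with matrix $A_t-\Gamma_tC_t$, forced by bounded drifts and Brownian noise. This gives (D).

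Next, let $(X,Y)$ start from $x$, and put $X'_t=X_t+\varphi_t$. Here $\dot\varphi_t=(A_t+\Sigma\Theta_t)\varphi_t$, with initial value $x'-x$. Then $(X',Y)$ solves the model equations from $x'$, with the drifts
$$
f_t(X_t)-f_t(X'_t)+\Theta_t\varphi_t\qquad\mbox{and}\qquad g_t(X_t)-g_t(X'_t)-C_t\varphi_t
$$
added to $W$ and $B$ respectively. The time integrals of the squares of these drifts are at most $c\,|x-x'|^2$, over any horizon. Let $\mathcal{Z}$ be the Girsanov density that removes them. Under $\mathcal{Z}\cdot\PP$ the pair $(X',Y)$ has the law of the model started from $x'$, and
$$
\EE|\log\mathcal{Z}|\leq c\,(|x-x'|+|x-x'|^2).
$$

If $V_s(x),V_s(x')\leq R$, then $|x-x'|\leq2R$. So $\varphi$ tends to zero uniformly, while $V_{s+k}(X)$ has bounded mean by (D). The domination in (C) holds on the event $\{\mathcal{Z}\geq1/M\}$, whose probability tends to one uniformly as $M\to\infty$. This proves (C).

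If $d(x,x')<1$, the law of $(X',Y)$ is within $\EE(1-\mathcal{Z})^+\leq c\,\delta\,d(x,x')$ of the law of the model started from $x'$, in total variation. Gluing on a maximal coupling of these two laws gives (S), with $\alpha=1/4+c\,\delta$ and $L=c\,\delta$. It remains to take $\delta$ small.
\end{proof}

In the setting of \cite{bdm17} we have $f=g=0$ and $\Sigma$ is invertible. The gain $\Theta_t$ then exists trivially, and the Kalman gain serves as $\Gamma_t$, by Bucy's theorem as proved there. The exponential forgetting of the Kalman-Bucy filter and that of the Navier-Stokes filter are thus two cases of Theorem \ref{main}.

\begin{thebibliography}{99}

\bibitem{az97} R. Atar and O. Zeitouni. Exponential stability for nonlinear filtering. Ann. Inst. H. Poincar\'e Probab. Statist. vol. 33 (1997).

\bibitem{bs78} D.P. Bertsekas and S.E. Shreve. Stochastic Optimal Control: The Discrete Time Case. Academic Press (1978).

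\bibitem{bdm17} A.N. Bishop and P. Del Moral. On the stability of Kalman-Bucy diffusion processes. SIAM J. Control Optim. vol. 55, no. 6. pp. 4015--4047 (2017). arXiv:1610.04686.

\bibitem{bucy67} R.S. Bucy. Global theory of the Riccati equation. J. Comput. System Sci. vol. 1. pp. 349--361 (1967).

\bibitem{dmg01} P. Del Moral and A. Guionnet. On the stability of interacting processes with applications to filtering and genetic algorithms. Ann. Inst. H. Poincar\'e Probab. Statist. vol. 37 (2001).

\bibitem{dfmp09} R. Douc, G. Fort, E. Moulines and P. Priouret. Forgetting the initial distribution for hidden Markov models. Stochastic Process. Appl. vol. 119 (2009).

\bibitem{dglm10} R. Douc, E. Gassiat, B. Landelle and E. Moulines. Forgetting of the initial distribution for nonergodic hidden Markov chains. Ann. Appl. Probab. vol. 20 (2010).

\bibitem{gw17} M. Gerber and N. Whiteley. Stability with respect to initial conditions in $V$-norm for nonlinear filters with ergodic observations. J. Appl. Probab. vol. 54 (2017).

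\bibitem{hm06} M. Hairer and J.C. Mattingly. Ergodicity of the 2D Navier-Stokes equations with degenerate stochastic forcing. Ann. of Math. vol. 164. pp. 993--1032 (2006).

\bibitem{hm08} M. Hairer and J.C. Mattingly. Spectral gaps in Wasserstein distances and the 2D stochastic Navier-Stokes equations. Ann. Probab. vol. 36. pp. 2050--2091 (2008).

\bibitem{hms11} M. Hairer, J.C. Mattingly and M. Scheutzow. Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations. Probab. Theory Related Fields. vol. 149. pp. 223--259 (2011).

\bibitem{hps26} F. Hoffmann, S. Park and A.M. Stuart. Large-time behavior and accuracy of the mean-field ensemble Kalman filter in the linear detectable setting. arXiv:2606.07729 (2026).

\bibitem{kb61} R.E. Kalman and R.S. Bucy. New results in linear filtering and prediction theory. J. Basic Eng. vol. 83. pp. 95--108 (1961).

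\bibitem{km24} J.W. Kim and P.G. Mehta. Variance decay property for filter stability. IEEE Trans. Automat. Control (2024).

\bibitem{kv08} M.L. Kleptsyna and A.Yu. Veretennikov. On discrete time ergodic filters with wrong initial data. Probab. Theory Related Fields. vol. 141 (2008).

\bibitem{ks18} A. Kulik and M. Scheutzow. Generalized couplings and convergence of transition probabilities. Probab. Theory Related Fields. vol. 171 (2018).

\bibitem{kunita71} H. Kunita. Asymptotic behavior of the nonlinear filtering errors of Markov processes. J. Multivariate Anal. vol. 1 (1971).

\bibitem{mehta26} P.G. Mehta. Duality theory for filter stability in hidden Markov models. arXiv:2610.15085 (2026).

\bibitem{np26} M.V.H. Nguyen and S. Park. A PDE approach to quantitative asymptotic stability of the optimal filter in the linear detectable setting. arXiv:2610.02850 (2026).

\bibitem{op96} D. Ocone and E. Pardoux. Asymptotic stability of the optimal filter with respect to its initial condition. SIAM J. Control Optim. vol. 34. pp. 226--243 (1996).

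\bibitem{okb21} L. Olja\v{c}a, T. Kuna and J. Br\"ocker. Exponential stability and asymptotic properties of the optimal filter for signals with deterministic hyperbolic dynamics. arXiv e-print (2021).

\bibitem{tvh14} X.T. Tong and R. van Handel. Conditional ergodicity in infinite dimension. Ann. Probab. vol. 42. pp. 2243--2313 (2014).

\bibitem{vh09} R. van Handel. The stability of conditional Markov processes and Markov chains in random environments. Ann. Probab. vol. 37. pp. 1876--1925 (2009).

\bibitem{vh12} R. van Handel. On the exchange of intersection and supremum of $\sigma$-fields in filtering theory. Israel J. Math. vol. 192 (2012).

\bibitem{villani} C. Villani. Topics in Optimal Transportation. American Mathematical Society (2003).

\bibitem{whiteley21} N. Whiteley. Dimension-free Wasserstein contraction of nonlinear filters. Stochastic Process. Appl. vol. 135 (2021).

\end{thebibliography}
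\end{document}
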